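\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{thm*}{Theorem}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fj}{\mathfrak j}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\hmu}{\widehat\mu}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Bernstein projectors and $L$-packets for wildly ramified tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

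\begin{abstract}
Let $G$ be a connected reductive group with compact center over a finite extension of $\mathbb Q_p$, with $p$ arbitrary. To each sufficiently regular character of any anisotropic maximal torus, tame or wild, we attach a supercuspidal representation and compute its Bernstein projector on all of $G$. These representations form stable $L$-packets, which satisfy the endoscopic character identities and the formal degree conjecture. For the Plancherel measure they have density one in the discrete series.
\end{abstract}

\maketitle

\section{Introduction}

Two lines of work on reductive $p$-adic groups meet in this paper. Suppose $k$ is a finite extension of $\mathbb Q_p$, $\bG$ is a connected reductive $k$-group, and $G=\bG(k)$. We assume the center of $G$ is compact, as it is when $\bG$ is semisimple.

The first line of work seeks explicit formulas for elements of the Bernstein center.

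\begin{itemize}
\item Bezrukavnikov--Kazhdan--Varshavsky \cite{BKV} wrote the depth $r$ projector as an Euler--Poincar\'e sum over the building. Under a hypothesis on $p$, they deduced that it is stable.
\item Barbasch--Ciubotaru--Moy \cite{BCM} refined the depth zero formula using Peter--Weyl idempotents. They expected a single component of positive depth to call for refinements of the minimal $K$-types. Moy--Savin \cite{MS} decomposed the formula at positive depth, and Dat--Fintzen \cite{DF} constructed finer systems of idempotents for tame groups.
\end{itemize}

The second seeks the $p$-adic analogue of Harish-Chandra's description of the discrete series by characters of compact tori.

\begin{itemize}
\item Adler \cite{A} and Yu \cite{Y} constructed supercuspidal representations from tamely ramified tori. Fintzen--Schwein \cite{FS} extended the construction to all $p$, still for tame tori.
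\item Characters of tame supercuspidals were computed by Murnaghan \cite{M}, Adler--Spice \cite{AS}, DeBacker--Spice \cite{DS} and Spice \cite{Sp}. Kaletha \cite{K2} arranged the regular ones into $L$-packets. For large $p$, Fintzen--Kaletha--Spice \cite{FKS} proved stability and the endoscopic character identities. Schwein \cite{Sc} verified the formal degree conjecture of \cite{HII} for these packets.
\end{itemize}

When $p$ is small or $\bG$ is wildly ramified, there may be wildly ramified elliptic tori, and these constructions do not reach them. The local Langlands correspondence is known by other methods for particular groups, notably the classical ones, and Kaletha \cite{K3} has described what it should look like for general tori. For general $\bG$ we know of no earlier construction of $L$-packets from wild tori.

Here we treat all tori and all $p$, for characters far from the walls. Let $\bT\subset\bG$ be an anisotropic maximal torus and $\theta$ a character of $T$. Choose $X\in\ft$ with $\theta(e^Z)=\psi(\pr XZ)$ for $Z$ in a fixed small lattice. We call $\theta$ \emph{sufficiently regular} if $|\alpha(X)|\ge R$ for all roots $\alpha$, where $R$ does not depend on $\theta$. The numbers $|\alpha(X)|$ need not be comparable to one another. Fix $\chi$-data $(\chi_\alpha)$, and for $t\in T$ set
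\begin{equation}\label{ctheta}
c_\theta(t)=\theta(t)\prod_{\alpha(t)\ne1}\chi_\alpha\Big(\frac{\alpha(t)-1}{\alpha(X)}\Big),
\end{equation}
the product being over Galois orbits of symmetric roots. Below, $\lambda$ is a Weil index, $D$ is the Weyl discriminant, and $\hmu$ is the Fourier transform of an orbital integral.

\begin{thm*}
To every anisotropic maximal torus $T$ and sufficiently regular character $\theta$ there is attached an irreducible supercuspidal representation $\pi=\pi(T,\theta)$, with the following properties.
\begin{itemize}
\item The character of $\pi$ vanishes off the compact elements. These are covered by the conjugates of finitely many sets $\gamma\exp\fg_\gamma(\delta)$, independent of $\theta$, on each of which
$$
\Theta_\pi(\gamma e^Y)=D(\gamma)^{-1/2}\,\frac{\lambda(\fg_\gamma)}{\lambda(\fg)}
\sum_{\substack{g\in G_\gamma\backslash G\\ g^{-1}\gamma g\in T}}c_\theta(g^{-1}\gamma g)\ \hmu^{G_\gamma}_{gX}(Y).
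$$
\item Let $\varphi$ be the Langlands parameter of $(T,\theta)$. The representations attached to the stable conjugates of $(T,\theta)$ form a packet $\Pi_\varphi$, which is a torsor for the character group of $S_\varphi/Z(\widehat G)^\Gamma$. Inequivalent parameters have disjoint packets.
\item The sum of the characters in $\Pi_\varphi$ is stable, and the endoscopic character identities hold in the form of Theorem \ref{endo}.
\item The formal degree of $\pi$ is $|\gamma(0,\Ad\circ\varphi,\psi)|/|S_\varphi|$, as conjectured in \cite{HII}.
\item Let $K_n=\exp(\varpi^nL)$ for a lattice $L\subset\fg$, and give each discrete series representation $\pi$ the weight $d(\pi)\dim\pi^{K_n}$. The share of the total weight carried by the $\pi(T,\theta)$ tends to $1$ as $n\to\infty$.
\end{itemize}
\end{thm*}

The projector of the Bernstein component $\{\pi\}$ is $d(\pi)\Theta_\pi(x^{-1})$, and it is the sum of the conjugates of one Peter--Weyl idempotent. The Theorem thus evaluates these projectors of positive depth everywhere, and shows that their sum over a packet is stable.

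We sketch the argument. A wild torus need not fit the Moy--Prasad filtrations, so we do not use them. Instead we rescale the root space of $\alpha$ by about $|\alpha(X)|^{-1/2}$. After rescaling, any fixed lattice in $\fg/\ft$ generates a Heisenberg group modulo a subgroup acting trivially. The torus acts by the Weil representation of the symplectic $k$-space $\fg/\ft$, and its character supplies the signs in \eqref{ctheta}. Since the lattice is at our disposal, we adapt it to $\gamma$. A count of $L^2$-norms then gives the descent to $G_\gamma$. Finally, both sides of an endoscopic identity are locally combinations of the same finitely many functions $\hmu$, so it suffices to compare them at a few very regular elements.

The intertwining argument is Howe's \cite{H2}. Twisting by the Weil representation of $\fg/\ft$ is the device of Duflo's orbit method \cite{Du}, and the character formula has the shape of Bouaziz's for real groups \cite{Bo}. The use of Waldspurger's theorem for stability follows \cite{DS,K1,FKS}.

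Section \ref{notation} fixes notation and constructs the lattices. Section \ref{heisenberg} constructs $\pi(T,\theta)$, and section \ref{character} computes its character. Section \ref{packets} treats $L$-packets, section \ref{density} treats density, and the appendix treats formal degrees.

The result has limits. The bound $R$ is not explicit, and characteristic zero is essential. The endoscopic identities are proved up to a scalar of absolute value one, which we do not compare with the Whittaker normalization. Nor do we compare our parameters with those of other constructions. For characters near a wall, we expect the same method to give a reduction to a twisted Levi subgroup.

\section{Notation, review and results on lattices}\label{notation}

\subsection{Notation}
Let $\varpi$ be a uniformizer of $k$, $q=|\varpi|^{-1}$, $\Gamma$ the absolute Galois group, and $\psi$ a nontrivial character of $k$. Boldface letters denote $k$-groups and italic letters their $k$-points. The adjoint action is written $gY$. Fix a nondegenerate invariant symmetric form $\pr{\ }{\ }$ on $\fg$.

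\begin{itemize}
\item A nondegenerate subspace $V\subset\fg$ carries its self-dual measure, and groups carry the measures compatible with $\exp$. For a lattice $L\subset V$, let $L^\vee\subset V$ be its dual for $\psi(\pr{\ }{\ })$. Let $\lambda(V)$ be the Weil index of $\frac12\pr AA$, that is, the integral of $\psi(\frac12\pr AA)$ over a large lattice of $V$.
\item For semisimple $\gamma\in G$, let $\bG_\gamma$ be the connected centralizer, and $D(\gamma)=|\det(1-\Ad\gamma\,|\,\fg/\fg_\gamma)|$. We use $D$ on Lie algebras likewise.
\item For regular semisimple $X\in\fg$, put $\omega_X(A,B)=\pr X{[A,B]}$. The orbit $GX$ carries the measure $\mu_X$ which is self-dual for $\psi\circ\omega_X$. Its Fourier transform $\hmu_X(Y)=\int\psi(\pr\xi Y)\,d\mu_X(\xi)$ is a locally integrable function, locally constant on the regular set \cite{HC}.
\end{itemize}

\subsection{Neighborhoods of semisimple elements}\label{slices}
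Fix a faithful representation of $\bG$. Let $\fg(\delta)$ be the set of elements whose eigenvalues in it have absolute value less than $\delta$, and use the same notation for subalgebras. For small $\delta$, the exponential is an equivariant measure preserving homeomorphism of $\fg(\delta)$ onto an open and closed subset of $G$.

Let $U(\gamma,\delta)$ be the union of the conjugates of $\gamma\exp\fg_\gamma(\delta)$. We recall the standard facts of Harish-Chandra descent, valid when $\delta$ is small in terms of $\gamma$.

\begin{itemize}
\item[(i)] For $Y\in\fg_\gamma(\delta)$, the matrix $\gamma$ is a polynomial over $k$ in $\gamma e^Y$. The polynomial depends only on the eigenvalues of $\gamma e^Y$.
\item[(ii)] The set $U(\gamma,\delta)$ is open and closed. The map $G\times_{G_\gamma}\fg_\gamma(\delta)\to U(\gamma,\delta)$ is a local isomorphism with Jacobian $D(\gamma)$.
\item[(iii)] However $\delta=\delta(\gamma)$ is chosen, finitely many $U(\gamma,\delta)$ cover the compact elements of $G$.
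\end{itemize}

\subsection{Regular elements}\label{roots}
Let $\bT$ be any maximal torus, $\Phi$ its roots, $T_c$ the maximal compact subgroup of $T$, and $\fm=\ft^\perp$. For $X\in\ft$ put $\reg(X)=\min_{\alpha\in\Phi}|\alpha(X)|$. Fix norms on $\ft$ and $\fm$.

\begin{lemma}\label{weyl}
There is $c>0$ so that $|wX-X|\ge c\reg(X)$ for all $X\in\ft$ and all $w\ne1$ in the absolute Weyl group.
\end{lemma}

\begin{proof}
The average $X'$ of $X$ over the group generated by $w$ is fixed by $w$, so $\alpha(X')=0$ for some root $\alpha$. Then $|\alpha(X)|=|\alpha(X-X')|$, which is bounded by a constant times $|wX-X|$.
\end{proof}

Write $\fm=\bigoplus\fm_o$, where $o$ runs over the orbits of $\Gamma\times\{\pm1\}$ on $\Phi$. Pick $\alpha\in o$, and let $F$ be the field of definition of the pair $\pm\alpha$. The root is \emph{symmetric} if its own field of definition $k_\alpha$ is a quadratic extension of $F$. Put $E=k_\alpha$ in that case and $E=F\times F$ otherwise.

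We may identify $\fm_o$ with $E$ so that:
\begin{itemize}
\item $t\in T$ acts by an element $z_o(t)$ of norm one, namely $\alpha(t)$ or $(\alpha(t),\alpha(t)^{-1})$;
\item $\ad X$ acts by an element $a_o=-\bar a_o$, namely $\alpha(X)$ or $(\alpha(X),-\alpha(X))$;
\item $\pr AB=\tr_{E/k}(bA\bar B)$ for some $b\in F^\times$, so $\omega_X(A,B)=\tr_{E/k}(a_obA\bar B)$.
\end{itemize}

The nonzero elements $a=-\bar a$ of $E$ form finitely many classes modulo squares of $F^\times$. Fix representatives. Given regular $X$, choose $r_o\in F^\times$ so that $r_o^2a_o$ is a representative, and let $s:\fm\to\fm$ be multiplication by $r_o$ on $\fm_o$. Then $s$ commutes with $T$, and \emph{the form $\omega_X(s\,\cdot,s\,\cdot)$ belongs to a finite set independent of $X$}. Over $\bar k$, the map $s$ acts on the $\alpha$-root space by a scalar $r_\alpha$, and $|r_\alpha|^2|\alpha(X)|$ is bounded above and below.

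\subsection{The lattices}\label{lattices}
Choose a $T_c$-stable lattice $\Lambda\subset\fm$ which is the sum of its intersections with the subspaces attached to the Galois orbits of roots. Put $\fl_1=s\Lambda$. Take $\Lambda$ so small that $\psi(\frac12\omega_X(\fl_1,\fl_1))=1$ for all regular $X$. Let $\fl\supset\fl_1$ be the dual of $\fl_1$ for $\psi\circ\omega_X$, so $s^{-1}\fl$ is one of finitely many lattices. Set
$$
\fj=\ft(\delta)\oplus\fl,\qquad \fj_1=\ft(\delta)\oplus\fl_1,\qquad J^\circ=\exp\fj,\qqu\!J_1=\exp\fj_1 .
$$
\emph{Throughout, $\Lambda$ is chosen first, then $\delta$ is taken small, and then $\reg(X)$ is taken large.} The lattice $\fl$ shrinks to $0$ as $\reg(X)\to\infty$, so $\fj\subset\fg(\delta)$.

\begin{lemma}\label{cell}
\begin{itemize}
\item[(i)] $[\fj,\fj]\subset p^2\fj_1$. In particular $J_1\subset J^\circ$ are groups, and $J^\circ=\exp\ft(\delta)\exp\fl$.
\item[(ii)] $X+\fj_1^\vee=J^\circ\big(X+\ft(\delta)^\vee\big)$.
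\end{itemize}
\end{lemma}

\begin{proof}
Since $s$ commutes with $\ad\ft$, we have $[\ft(\delta),\fl]\subset p^2\fl_1$ for small $\delta$. Let $E_\alpha$ be fixed root vectors. The bracket of $r_\alpha E_\alpha$ and $r_\beta E_\beta$ is a fixed multiple of
$(r_\alpha r_\beta/r_{\alpha+\beta})\,s(E_{\alpha+\beta})$ when $\alpha+\beta$ is a root. Up to a bounded factor,
$$
\Big|\frac{r_\alpha r_\beta}{r_{\alpha+\beta}}\Big|^2\quad\text{equals}\quad\frac{|\alpha(X)+\beta(X)|}{|\alpha(X)|\,|\beta(X)|}\ \le\ \reg(X)^{-1}.
$$
When $\beta=-\alpha$, the bracket lies in $\ft\otimes\bar k$ and has size $O(\reg(X)^{-1})$. This proves (i).

For (ii), note $\fj_1^\vee=\ft(\delta)^\vee\oplus[X,\fl]$. By (i) and duality, $[\fj,\fj_1^\vee]\subset p^2\fj_1^\vee$. Hence $J^\circ$ preserves $X+\fj_1^\vee$. Suppose $\xi=X+u+[X,A]$, with $u\in\ft(\delta)^\vee$ and $A\in p^m\fl$. Then $e^A\xi\equiv\xi+[A,X]=X+u$ modulo $p^{m+1}\fj_1^\vee$. Iterating, we conjugate $\xi$ into $X+\ft(\delta)^\vee$.
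\end{proof}

\section{Heisenberg groups and idempotents}\label{heisenberg}

Let $(\rho,S)$ be the smooth Heisenberg representation of $(\fm,\omega_X)$, so
$$
\rho(A)\rho(B)=\psi(\tfrac12\omega_X(A,B))\,\rho(A+B).
$$
It is the tensor product of the corresponding representations $S_o$ of the $\fm_o$. The space $S^{\fl_1}$ of $\rho(\fl_1)$-fixed vectors is irreducible under $\rho(\fl)$, of dimension $[\fl:\fl_1]^{1/2}$. If $P$ is the projection onto it, then
\begin{equation}\label{traceH}
\tr(\rho(A)P)=\dim S^{\fl_1}\cdot1_{\fl_1}(A)\qquad(A\in\fm).
\end{equation}

\subsection{The Weil representation of a torus}
Suppose $\bT$ is anisotropic. Fix $\chi$-data \cite{LS1} which are of finite order and trivial on the asymmetric roots. For a symmetric orbit $o$, this provides a character $\chi_o=\chi_\alpha$ of $E^\times$ whose restriction to $F^\times$ is the quadratic character of $E/F$. For the other orbits put $\chi_o=1$. In both cases, the form $\frac u2\pr AA$ on $\fm_o$, with $u\in F^\times$, has Weil index $\chi_o(u)\lambda(\fm_o)$.

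For $z\ne1$ of norm one in $E$, define an operator on $S_o$ by
$$
I_z=|\det(z-1)|^{-1/2}\int_{\fm_o}\psi(Q_z(C))\rho(C)\,dC,\qquad Q_z(C)=\tfrac12\omega_X\big((z-1)^{-1}C,C\big).
$$
Here determinants are over $k$, and $dC$ is self-dual for $\psi\circ\omega_X$. This is Howe's formula \cite{H1,Th}; on each vector the integral stabilizes over large lattices. Substituting $C=(z-1)A$ shows that $I_z$ is a multiple of $\int\rho(zA)\rho(-A)\,dA$. Hence $I_z\rho(B)=\rho(zB)I_z$.

\begin{prop}\label{weil}
Set $\mathsf w_o(1)=1$ and
$$
\mathsf w_o(z)=\lambda(\fm_o)^{-1}\chi_o\Big(\frac{z-1}{a_o}\Big)I_z\qquad(z\ne1).
$$
Then $\mathsf w_o$ is a smooth representation of the norm one group. For fixed $z\ne1$ and $\Lambda$ small enough, its trace at $z$ on $S_o^{\fl_1\cap\fm_o}$ is
$$
|\det(z-1)|^{-1/2}\,\lambda(\fm_o)^{-1}\chi_o\Big(\frac{z-1}{a_o}\Big).
$$
\end{prop}

\begin{proof}
Suppose $z,z',zz'\ne1$. By irreducibility, $I_zI_{z'}$ is a multiple of $I_{zz'}$. We find the multiple by comparing the coefficients of $\rho(0)$. We have $Q_z(C)=\frac14\tr_{E/k}\big(a_ob\frac{z+1}{z-1}C\bar C\big)$, and therefore
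$$
Q_z(C)+Q_{z'}(C)=\frac u2\pr CC,\qquad u=\frac{a_o(zz'-1)}{(z-1)(z'-1)}\in F^\times.
$$
The Gaussian integral gives $I_zI_{z'}=\lambda(\fm_o)\chi_o(u)I_{zz'}$, which says $\mathsf w_o(z)\mathsf w_o(z')=\mathsf w_o(zz')$. Multiplying by $\mathsf w_o(y)$ for a generic $y$ gives $\mathsf w_o(z)\mathsf w_o(z^{-1})=1$ as well. So $\mathsf w_o$ is a homomorphism. It is smooth because $z\mapsto\mathsf w_o(z)v$ is locally constant away from $1$. The trace follows from \eqref{traceH}, once $\psi\circ Q_z$ is trivial on $\fl_1\cap\fm_o$.
\end{proof}

Put $\mathsf w(t)=\bigotimes\mathsf w_o(z_o(t))$. Since $\chi_o(r_o^2)=1$, the map $s$ identifies $(\rho,\mathsf w)$ with one of finitely many models. So the smallness of $\Lambda$ in the Proposition is uniform in $X$. For the same reason, $\exp\ft(\delta)$ acts trivially on $S^{\fl_1}$ for a $\delta$ independent of $X$.

\subsection{A representation of $J$}

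\begin{prop}\label{sigma}
For any maximal torus, the formula
$$
\sigma(e^{Z+A})=\psi(\pr XZ)\,\rho(A)\qquad(Z\in\ft(\delta),\ A\in\fl)
$$
defines an irreducible representation of $J^\circ$ on $S^{\fl_1}$. The subgroup $J_1$ acts by the character $\eta_X(e^Y)=\psi(\pr XY)$, and $\sigma$ is the only irreducible representation of $J^\circ$ containing $\eta_X$.
\end{prop}

\begin{proof}
The term of degree $m$ in the Campbell--Hausdorff series is a Lie polynomial whose coefficients have $p$-adic valuation at least $-(m-1)$ \cite[II.8]{Bk}. By Lemma \ref{cell}, brackets of degree $m\ge2$ in $\fj$ lie in $p^{2(m-1)}\fj_1$. So every term of degree $m\ge2$ has its $\fm$-component in $p\fl_1\subset2\fl_1$. Adding such a component to $A\in\fl$ does not change $\rho(A)$ on $S^{\fl_1}$.

For $m\ge3$, the pairing of the term with $X$ lies in $p^{m-3}\omega_X(\fj,\fj_1)$, on which $\psi$ is trivial. For $m=2$ the pairing is $\frac12\omega_X(A,A')$, where $A,A'$ are the $\fm$-components of the two arguments. This is the multiplication rule of $\rho$. The last assertion is the Stone--von Neumann theorem for $J^\circ/J_1\cong\fl/\fl_1$.
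\end{proof}

Suppose $\bT$ is anisotropic, and $\theta$ is a character of $T$ with
\begin{equation}\label{diff}
\theta(e^Z)=\psi(\pr XZ)\qquad(Z\in\ft(\delta)).
\end{equation}
Let $J=TJ^\circ$. Since $T\cap J^\circ=\exp\ft(\delta)$, the rule $\sigma(t)=\theta(t)\mathsf w(t)$ extends $\sigma$ to $J$. We define
$$
\pi(T,\theta)=\text{c-Ind}_J^G\,\sigma .
$$

There are finitely many conjugacy classes of maximal tori. Fix for each a lattice $\Lambda$, and fix one $\delta=\delta_0$ that serves for all. Every $\theta$ has an $X$ satisfying \eqref{diff} for $\delta_0$, unique modulo $\ft(\delta_0)^\vee$. The phrase \emph{$\theta$ is sufficiently regular} means $\reg(X)\ge R$. The bound $R$ depends only on the data fixed so far and on those named in the statement at hand.

\subsection{Intertwining}

\begin{lemma}\label{intertwine}
Let $X\in\ft$ and $X'\in\ft'$ be sufficiently regular elements of two Cartan subalgebras. If $g\in G$ intertwines $\eta_X$ with $\eta_{X'}$, then $g\in J'^\circ nJ^\circ$, where $n\ft=\ft'$ and $nX-X'\in\ft'(\delta)^\vee$. If $X'=X$, then $g\in J^\circ TJ^\circ$.
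\end{lemma}

\begin{proof}
The two characters agree on $\exp(g\fj_1\cap\fj_1')$ exactly when $g(X+\fj_1^\vee)$ meets $X'+\fj_1'^\vee$. By Lemma \ref{cell}, $g\in J'^\circ nJ^\circ$ with $n(X+u)=X'+u'$, where $u\in\ft(\delta)^\vee$ and $u'\in\ft'(\delta)^\vee$. These elements are regular, so $n\ft=\ft'$. If $X'=X$, Lemma \ref{weyl} forces $n\in T$.
\end{proof}

\begin{thm}\label{construction}
Suppose $\bT$ is anisotropic and $\theta$ is sufficiently regular.
\begin{itemize}
\item[(i)] $\pi(T,\theta)$ is irreducible and supercuspidal, with formal degree
$$
d_X=|\det(\ad X\,|\,\fm)|^{1/2}/\meas(T).
$$
\item[(ii)] It does not change if we shrink $\Lambda$ and $\delta$ by given amounts, or change the choice of $X$.
\item[(iii)] It depends only on the pair $(T,c_\theta)$, with $c_\theta$ restricted to the regular elements. It determines this pair up to $G$-conjugacy.
\item[(iv)] An irreducible representation of $G$ containing $\eta_X$ is $\pi(T,\theta')$ for some $\theta'$ satisfying \eqref{diff}.
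\end{itemize}
\end{thm}

\begin{proof}
By Lemma \ref{intertwine} the intertwining of $\sigma$ is $J$, so the induced representation is irreducible and supercuspidal. Its formal degree is $\dim\sigma/\meas(J)$. We have $\meas(J)=\meas(T)\meas(\fl)$ and $\dim\sigma=|\det(\ad X|\fm)|^{1/2}\meas(\fl)$. This proves (i).

The group $J$ is generated by $T$ and $\exp\fl$, so $\sigma$ does not depend on $\delta$. Shrinking $\Lambda$ enlarges both $J$ and $S^{\fl_1}$, and the new $\sigma$ contains the old one. Frobenius reciprocity identifies the induced representations. Changing $X$ by a bounded amount multiplies each $a_o$ by the square of an element of $F$ close to $1$. This changes neither $\fl$, $\fl_1$, $c_\theta$ nor the class of $\sigma$. This proves (ii).

For regular $t$, the operator $\sigma(t)$ is $c_\theta(t)\lambda(\fm)^{-1}\bigotimes I_{z_o(t)}$. Also $c_\theta$ determines $X$ up to a bounded amount. This gives the first half of (iii). Conversely, suppose $\pi(T,\theta)\cong\pi(T',\theta')$. By Lemma \ref{intertwine} and (ii), we may conjugate so that $T'=T$, $X'=X$ and the lattices agree. An element intertwining $\sigma$ with $\sigma'$ then lies in $J$, so $\sigma\cong\sigma'$. They agree on $J^\circ$, where they are irreducible, so $\sigma=\sigma'$ and $c_\theta=c_{\theta'}$.

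The irreducible representations of $J$ containing $\eta_X$ are the twists of $\sigma$ by characters of $J/J^\circ=T/\exp\ft(\delta)$. This gives (iv).
\end{proof}

\section{The projector for a toral component}\label{character}

\subsection{The character formula}
Let $\bT$ be anisotropic and $\pi=\pi(T,\theta)$. Let $f$ be the character of $\sigma$, extended by zero to $G$. The Frobenius formula reads
\begin{equation}\label{frobenius}
\Theta_\pi(x)=\sum_{y\in G/J}f(y^{-1}xy).
\end{equation}
This is an identity of distributions, in which only finitely many terms are nonzero on a given test function. Multiplied by $d_X$, and with $x$ inverted, it presents the projector of $\pi$ as a sum of conjugate Peter--Weyl idempotents. We now evaluate it.

\begin{thm}\label{charformula}
Let $\gamma\in G$ be semisimple and $\delta$ small. If $\theta$ is sufficiently regular in terms of $\gamma$ and $\delta$, then for regular $Y\in\fg_\gamma(\delta)$,
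$$
\Theta_\pi(\gamma e^Y)=D(\gamma)^{-1/2}\,\frac{\lambda(\fg_\gamma)}{\lambda(\fg)}
\sum_{\substack{g\in G_\gamma\backslash G\\ g^{-1}\gamma g\in T}}c_\theta(g^{-1}\gamma g)\ \hmu^{G_\gamma}_{gX}(Y).
$$
\end{thm}

By \eqref{frobenius}, $\Theta_\pi$ vanishes off the compact elements. By \ref{slices}(iii), one bound $R$ therefore suffices to describe $\Theta_\pi$ everywhere.

\subsection{Some preliminary results}
The first Lemma is the case $\gamma=1$.

\begin{lemma}\label{lie}
On $\fg(\delta)$ we have $\hmu_X(Y)=\sum_{y\in G/J}f(y^{-1}e^Yy)$. Only finitely many terms are nonzero on a given test function.
\end{lemma}

\begin{proof}
The set $\exp\fg(\delta)$ is open and closed, and $\fl$ is small, so $J\cap\exp\fg(\delta)=J^\circ$. By \eqref{traceH}, on $\fg(\delta)$ we have
$$
f(e^Y)=\dim\sigma\cdot\psi(\pr XY)\,1_{\fj_1}(Y).
$$
For a lattice $L\subset\ft$, let $N(X,L)$ be the average of $\hmu_{X+u}$ over $u\in L^\vee$. For $\phi\in C_c^\infty(\fg)$, put $\widehat\phi(\xi)=\int\phi(Y)\psi(\pr\xi Y)\,dY$. Then $\int_{\fj_1}\psi(\pr XY)\phi(gY)\,dY$ is the average of $\widehat\phi(g\xi)$ over $\xi\in X+\fj_1^\vee$. By Lemma \ref{cell}(ii), this is a compactly supported function of $g$, since $T$ is compact.

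The measure $\mu_{X+u}$ is the image of $d_X\,dg$. So Lemma \ref{cell}(ii) and the Weyl integration formula give
\begin{equation}\label{average}
N(X,\ft(\delta))(\phi)=d_X\int_G\int_{\ft(\delta)\oplus\fl_1}\psi(\pr XY)\phi(gY)\,dY\,dg .
\end{equation}
As $d_X=\dim\sigma/\meas(J)$, the sum in the Lemma equals $N(X,\ft(\delta))$ on $\fg(\delta)$.

It remains to remove the average. We may assume \eqref{average} holds for $q\delta$ also. Since $(\ft(q\delta)\oplus\fl_1)\cap\fg(\delta)=\fj_1$, we get $N(X,\ft(\delta))=N(X,\ft(q\delta))$ on $\fg(\delta)$. This holds for all sufficiently regular $X$, hence for $\varpi^{-m}X$ with $m\ge0$. After rescaling, it says $N(X,\ft(q^m\delta))=N(X,\ft(q^{m+1}\delta))$ on $\fg(q^m\delta)\supset\fg(\delta)$. Finally $N(X,\ft(q^m\delta))\to\hmu_X$ as $m\to\infty$.
\end{proof}

For $\gamma\in T$, the construction of section \ref{heisenberg} applies to $(G_\gamma,T,\theta)$ with the lattice $\Lambda\cap\fg_\gamma$. Write $\fj_\gamma=\fj\cap\fg_\gamma$, $J_\gamma^\circ$, $J_\gamma$ and $f_\gamma$ for the resulting objects.

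\begin{lemma}\label{descent}
Let $\gamma\in T$, and take $\Lambda$ small in terms of $\gamma$. On the coset $\gamma J^\circ$, the function $f$ vanishes outside the $J^\circ$-conjugates of $\gamma J^\circ_\gamma$. For $Y\in\fj_\gamma$,
$$
f(\gamma e^Y)=D(\gamma)^{-1/2}\,\frac{\lambda(\fg_\gamma)}{\lambda(\fg)}\,c_\theta(\gamma)\,f_\gamma(e^Y).
$$
\end{lemma}

\begin{proof}
Factor $S$ according to whether $z_o(\gamma)=1$ or not. On the first factor $\mathsf w(\gamma)$ is trivial, and $e^Y$ acts only there. The trace on the second factor is given by Proposition \ref{weil}. This proves the formula.

Let $C\subset\gamma J^\circ$ be the union of the $J^\circ$-conjugates of $\gamma J^\circ_\gamma$. By \ref{slices}(i), an element of $J^\circ$ conjugating $\gamma e^Y$ to $\gamma e^{Y'}$ centralizes $\gamma$, so it lies in $J_\gamma^\circ$. Thus $J^\circ\times_{J_\gamma^\circ}\fj_\gamma\to C$ is a bijection, with Jacobian $D(\gamma)$. As $f_\gamma$ is an irreducible character of $J_\gamma^\circ$, the formula gives
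$$
\int_C|f|^2=D(\gamma)\cdot\frac{\meas(J^\circ)}{\meas(J^\circ_\gamma)}\cdot D(\gamma)^{-1}\meas(J_\gamma^\circ)=\meas(J^\circ).
$$
On the other hand, $\sigma$ is irreducible on $J^\circ$ and $\sigma(\gamma)$ is unitary. So Schur orthogonality gives $\int_{\gamma J^\circ}|f|^2=\meas(J^\circ)$. Hence $f$ vanishes on $\gamma J^\circ\setminus C$.
\end{proof}

\subsection{Proof of Theorem \ref{charformula}}
Let $\gamma_1,\dots,\gamma_m$ be the conjugates of $\gamma$ lying in $T$; there may be none. By Theorem \ref{construction}(ii), we may take $\Lambda$ small enough for all the $\gamma_i$, and use $\delta$ in the construction of $\sigma$.

Put $U=U(\gamma,\delta)$. By \ref{slices}(i), $U\cap T$ is the disjoint union of the cosets $\gamma_i\exp\ft(\delta)$. The set $U$ is open and closed, $T$ is compact, and $\fl$ is small. Therefore
$$
U\cap J=\coprod_i\gamma_iJ^\circ .
$$

Suppose $f(y^{-1}\gamma e^Yy)\ne0$. By Lemma \ref{descent} and \ref{slices}(i), $y^{-1}\gamma y$ is $J^\circ$-conjugate to some $\gamma_i$. So $y\in G_\gamma gJ$, with $g$ as in the Theorem. Distinct cosets $G_\gamma g$ give distinct double cosets. Indeed, if an element of $J$ conjugates $\gamma_i$ to $\gamma_{i'}$, then $\gamma_{i'}\in\gamma_iJ^\circ$, so $i=i'$; and the centralizer of $\gamma_i$ in $J$ is $J_{\gamma_i}\subset G_{\gamma_i}$.

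Fix such a $g$, with $g^{-1}\gamma g=\gamma_i$. The cosets in $G_\gamma gJ/J$ are the $gh J$ with $h\in G_{\gamma_i}/J_{\gamma_i}$. By Lemma \ref{descent}, their contribution to \eqref{frobenius} is
$$
D(\gamma)^{-1/2}\,\frac{\lambda(\fg_\gamma)}{\lambda(\fg)}\,c_\theta(\gamma_i)\sum_{h\in G_{\gamma_i}/J_{\gamma_i}}f_{\gamma_i}\big(h^{-1}e^{g^{-1}Y}h\big).
$$
By Lemma \ref{lie} for $G_{\gamma_i}$, the last sum is $\hmu^{G_\gamma}_{gX}(Y)$.

We must justify restricting \eqref{frobenius} to the slice. Let $\phi\in C_c^\infty(\fg_\gamma(\delta))$, and let $K\subset G$ be open and compact. The image of the measure $1_K\otimes\phi$ under $(x,Y)\mapsto x\gamma e^Yx^{-1}$ is a test function on $G$. On it, $\Theta_\pi$ agrees with the partial sum of \eqref{frobenius} over any large finite $K$-stable subset of $G/J$. That partial sum is a $K$-invariant function, so we may evaluate it on the slice against $\phi$. By the finiteness in Lemma \ref{lie}, the result is the one computed above. \qed

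\section{$L$-packets}\label{packets}

\subsection{Preliminaries}
Let $\bT\subset\bG$ be anisotropic, and let $\cJ$ be the set of $k$-embeddings $j:\bT\to\bG$ which are $\bG(\bar k)$-conjugate to the inclusion. Then
$$
G\backslash\cJ=\ker\big(H^1(k,\bT)\to H^1(k,\bG)\big),
$$
which is dual to $\widehat T^\Gamma/Z(\widehat G)^\Gamma$ \cite{Ko}. Transporting $\theta$ and the $\chi$-data by $j$, we obtain $\pi(j,\theta)$.

The $\chi$-data give an embedding $\xi_T:{}^LT\to{}^LG$ \cite[\S2.6]{LS1}. Let $\varphi$ be the composite of $\xi_T$ with the Langlands parameter of $\theta$. Define
$$
\Pi_\varphi=\{\,\pi(j,\theta)\ |\ j\in G\backslash\cJ\,\}.
$$

\begin{prop}
For sufficiently regular $\theta$, the centralizer $S_\varphi$ of $\varphi$ is the finite group $\widehat T^\Gamma$. The $\pi(j,\theta)$, $j\in G\backslash\cJ$, are pairwise inequivalent. The packet depends only on the class of $\varphi$, and inequivalent parameters have disjoint packets.
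\end{prop}

\begin{proof}
Fix a finite Galois extension $k'/k$ splitting all the maximal tori of $\bG$. Then $\varphi$ maps the Weil group of $k'$ into $\widehat T$, by the parameter of $\theta\circ N_{k'/k}$ times a fixed character. This character of $\bT(k')$ is nontrivial on every coroot. By Lemma \ref{weyl}, no $w\ne1$ fixes it. So the centralizer of the image is $\widehat T$, and $S_\varphi=\widehat T^\Gamma$. It also follows that $\varphi$ determines $\bT$ and $\cJ$ up to isomorphism.

If $\pi(j,\theta)\cong\pi(j',\theta)$, Lemma \ref{intertwine} lets us assume $j'=j\circ w$ with $wX-X$ bounded. Then $w=1$ by Lemma \ref{weyl}.

A change of $\chi$-data multiplies the product in \eqref{ctheta} by a character of $T$, and twists $\xi_T$ by the parameter of the same character \cite[\S\S2.5, 3.3, 3.5]{LS1}; see \cite{K3} for an invariant formulation. So the class of $\varphi$ and the triple $(\bT,\cJ,c_\theta)$, up to isomorphism, determine each other. Now apply Theorem \ref{construction}(iii).
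\end{proof}

For a function $\kappa$ on $G\backslash\cJ$, put $\Theta^\kappa=\sum_j\kappa(j)\Theta_{\pi(j,\theta)}$. Let $\cJ_\gamma=\{j\in\cJ\,|\,\gamma\in j(T)\}$. Theorem \ref{charformula} gives
\begin{equation}\label{packetformula}
\Theta^\kappa(\gamma e^Y)=D(\gamma)^{-1/2}\,\frac{\lambda(\fg_\gamma)}{\lambda(\fg)}\sum_{j\in G_\gamma\backslash\cJ_\gamma}\kappa(j)\,c_\theta(j^{-1}\gamma)\,\hmu^{G_\gamma}_{jX}(Y).
\end{equation}
Take $\gamma$ strongly regular. For $x$ in a fixed small neighborhood of $\gamma$, and $\theta$ sufficiently regular in terms of $\gamma$, this becomes
\begin{equation}\label{regularformula}
D(x)^{1/2}\,\Theta^\kappa(x)=\frac{\lambda(\ft)}{\lambda(\fg)}\sum_{j\in\cJ_x}\kappa(j)\,c_\theta(j^{-1}x).
\end{equation}

We use two consequences of Waldspurger's theorem that Fourier transform commutes with transfer. It is proved in \cite{W1} from the fundamental lemma, which holds by \cite{N,W2}, and it places no condition on $p$. Write $\widehat S_X$ for the sum of the $\hmu_{X'}$ over the rational classes in the stable class of $X$. Invariant forms are transported in the usual way, so that they agree on corresponding Cartan subalgebras.

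\begin{itemize}
\item[(W1)] Let $\bG_1\to\bG_2$ be an inner twist, with regular semisimple elements $X_1\leftrightarrow X_2$ and $Y_1\leftrightarrow Y_2$ in corresponding stable classes. Then $\lambda(\fg_1)\widehat S_{X_1}(Y_1)=\lambda(\fg_2)\widehat S_{X_2}(Y_2)$.
\item[(W2)] Let $\bH$ be endoscopic for $\bG$, and let $X_H\in\fh$ be $G$-regular. Then
$$
Y\mapsto\sum_{Y'}\Delta(Y',Y)\,D^H(Y')^{1/2}\,\widehat S_{X_H}(Y')
$$
is a linear combination of the functions $D(Y)^{1/2}\hmu_{X'}(Y)$, where $X'\in\fg$ corresponds to $X_H$.
\end{itemize}
Here and below, such sums run over stable classes, and transfer factors $\Delta$ are unitary and omit the term $\Delta_{IV}$.

\subsection{Stability}

\begin{thm}\label{stable}
For sufficiently regular $\theta$, the distribution $\Theta^1=\sum_{\pi\in\Pi_\varphi}\Theta_\pi$ is stable.
\end{thm}

\begin{proof}
A geometric semisimple class contains finitely many rational classes. So we may cover the compact elements by finitely many $U(\gamma,\delta)$, using all the rational classes in each geometric class that occurs, with the same $\delta$. Take $R$ large enough for all of them.

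Let $x_1=\gamma_1e^{Y_1}$ be strongly regular, with $\gamma_1$ from this list, and let $x_2=gx_1g^{-1}$ be stably conjugate to it. By \ref{slices}(i), $x_2=\gamma_2e^{Y_2}$, where $\gamma_2=g\gamma_1g^{-1}$ and $Y_2=gY_1$ are rational. The cocycle of $g$ lies in the torus centralizing $x_1$. Hence $\Ad g:\bG_{\gamma_1}\to\bG_{\gamma_2}$ is an inner twist.

Group the terms of \eqref{packetformula} for $\gamma_1$ into classes under $\bG_{\gamma_1}(\bar k)$. The element $j^{-1}\gamma_1$ is constant on each class, so the sum is $\sum c_\theta(j^{-1}\gamma_1)\widehat S_{jX}(Y_1)$ over the classes. Elliptic tori transfer to every inner form \cite[\S10]{Ko}. So $\Ad g$ matches these classes bijectively with those for $\gamma_2$, and it preserves the element $j^{-1}\gamma$ of $T$. By (W1), $\Theta^1(x_1)=\Theta^1(x_2)$.
\end{proof}

All members of $\Pi_\varphi$ have the same formal degree. So the sum of their Bernstein projectors is stable too.

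\subsection{Endoscopy}
Let $\bH$ be an endoscopic group of $\bG$, given with its element $s_H\in\widehat G$ and an embedding $\xi:{}^LH\to{}^LG$. Let $\bT$ be an anisotropic maximal torus of $\bH$, with stable class of embeddings $\cJ_H$. It transfers to a stable class $\cJ$ of embeddings in $\bG$. Fix $j_H\in\cJ_H$ and $j_0\in\cJ$, and restrict the $\chi$-data of $\bG$ to $\bH$.

By \cite[\S3.5]{LS1}, there is a character $\theta_\xi$ of $T$ with the following property. If $\varphi_H$ is the parameter of $\theta_H$ for $\bH$, then $\varphi=\xi\circ\varphi_H$ is the parameter of $\theta=\theta_H\theta_\xi$ for $\bG$. We use $\delta$ so small that one $X$ satisfies \eqref{diff} for both $\theta$ and $\theta_H$. Let $\kappa$ be the character of $G\backslash\cJ$ attached to $s_H\in S_\varphi$, normalized by
$$
\Delta(j_Ht,jt)=\kappa(j)\,\Delta(j_Ht,j_0t).
$$

\begin{thm}\label{endo}
Suppose $\theta$ is sufficiently regular in terms of $(\bH,\xi)$. There is a constant $c$ with $|c|=1$ so that, for all matching functions $\phi$ on $G$ and $\phi^H$ on $H$,
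$$
\sum_{\pi'\in\Pi_{\varphi_H}}\Theta_{\pi'}(\phi^H)=c\sum_{j\in G\backslash\cJ}\kappa(j)\,\Theta_{\pi(j,\theta)}(\phi).
$$
\end{thm}

\begin{proof}
Let $\Theta_H$ be the sum on the left, which is stable by Theorem \ref{stable}. By the Weyl integration formula, its transfer is the function $\Theta'$ given by
$$
D(x)^{1/2}\Theta'(x)=\sum_{x_H}\Delta(x_H,x)\,D^H(x_H)^{1/2}\,\Theta_H(x_H).
$$
We must show that $\Theta'-c\,\Theta^\kappa$ vanishes. It does so off the compact elements.

\emph{Step 1: very regular elements.} Use the $a$-data $a_\alpha=\alpha(X)$ to compute transfer factors \cite[\S3]{LS1}. The terms $\Delta_I$ and $\Delta_{III_1}$ of $\Delta(j_Ht,j_0t)$ do not depend on $t$. The term $\Delta_{III_2}$ is $\theta_\xi(t)$. The term $\Delta_{II}$ is the part of the product in \eqref{ctheta} belonging to the roots outside $\bH$. Thus, for a constant $c_0$ with $|c_0|=1$,
$$
\Delta(j_Ht,jt)\,c^H_{\theta_H}(t)=c_0\,\kappa(j)\,c_\theta(t).
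$$

Fix a strongly regular element of $G$. Let $x$ be near it, and $\theta$ sufficiently regular in terms of it. Insert \eqref{regularformula} for $H$ in the definition of $\Theta'(x)$. The resulting double sum runs over the $t\in T$ for which $j_Ht$ is a norm of $x$, each occurring once. These are the elements $j^{-1}x$ with $j\in\cJ_x$. Comparing with \eqref{regularformula} for $G$, we get
$$
\Theta'(x)=c\,\Theta^\kappa(x),\qquad c=c_0\,\lambda(\fg)/\lambda(\fh).
$$

\emph{Step 2: local form.} Let $\gamma\in G$ be semisimple. We use the descent theorem for transfer factors \cite[Theorem 1.6.A]{LS2}, together with the comparison of group and Lie algebra factors in \cite{W1}; compare \cite{K1,FKS}. It provides a finite family of semisimple elements $\gamma'\in H$, each with $\bH_{\gamma'}$ endoscopic for $\bG_\gamma$, and constants $b_{\gamma'}$. For small $\delta$, all $Y\in\fg_\gamma(\delta)$ with $\gamma e^Y$ strongly regular, and every stably invariant function $F$ on $H$,
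$$
\sum_{x_H}\Delta(x_H,\gamma e^Y)F(x_H)=\sum_{\gamma'}b_{\gamma'}\sum_{Y'}\Delta(Y',Y)F(\gamma'e^{Y'}).
$$

Take $F=(D^H)^{1/2}\Theta_H$, and $\delta$ so small that \eqref{packetformula} for $H$ applies at all the $\gamma'e^{Y'}$. As in the proof of Theorem \ref{stable}, $F(\gamma'e^{Y'})$ is a combination of functions $D^{H_{\gamma'}}(Y')^{1/2}\widehat S_{j'X}(Y')$ with $j'\in\cJ_H$. By (W2), $\Theta'(\gamma e^Y)$ is a combination of functions $\hmu^{G_\gamma}_{X'}(Y)$, where $X'\in\fg_\gamma$ is $\bG(\bar k)$-conjugate to $j_0X$. Any such $X'$ is $jX$ for some $j\in\cJ_\gamma$. Together with \eqref{packetformula}, this gives
\begin{equation}\label{difference}
(\Theta'-c\,\Theta^\kappa)(\gamma e^Y)=\sum_{j\in G_\gamma\backslash\cJ_\gamma}e_j\,\hmu^{G_\gamma}_{jX}(Y)\qquad(Y\in\fg_\gamma(\delta)),
\end{equation}
for some constants $e_j$. The index set is finite and independent of $\theta$.

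\emph{Step 3: the constants vanish.} Cover the compact elements by finitely many such $U(\gamma,\delta)$. For each of them and each $j$ in \eqref{difference}, choose $Y_j\in j\ft(\delta)$ with $\gamma e^{Y_j}$ strongly regular. These are finitely many choices, made independently of $\theta$.

By Lemma \ref{lie}, $\hmu^{G_\gamma}_{j'X}$ is the character of a representation of $G_\gamma$, composed with $\exp$. Apply Theorem \ref{charformula} to that character at the regular element $e^{Y_j}$. For $Z$ in a fixed small lattice of $j\ft$, we obtain
$$
\hmu^{G_\gamma}_{j'X}(Y_j+Z)=\sum_{j''}b_{j''}\,\psi(\pr{j''X}Z),\qquad b_{j''}\ne0,
$$
where $j''$ runs over the $G_\gamma$-conjugates of $j'$ with image $j(\bT)$. By Lemma \ref{weyl}, distinct embeddings $j''$ with this image give distinct characters of the lattice, once $R$ is large.

By Step 1, the left side of \eqref{difference} vanishes at $Y_j+Z$, provided the lattice was taken small enough. The coefficient of $\psi(\pr{jX}Z)$ on the right side is $e_jb_j$. Hence $e_j=0$.
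\end{proof}

\section{Density in the discrete series}\label{density}

Fix a lattice $L\subset\fg$, and put $K_n=\exp(\varpi^nL)$ for large $n$. For a set $\mathcal P$ of discrete series representations, define
$$
M_n(\mathcal P)=\sum_{\pi\in\mathcal P}d(\pi)\dim\pi^{K_n}.
$$
Let $\mathcal D$ be the whole discrete series. Let $\mathcal T_R$ be the set of $\pi(T,\theta)$ with $\reg(X)\ge R$, and let $\fg_{\rm ell}$ be the regular elliptic set.

\begin{thm}\label{densitythm}
For every large $R$, both $\meas(K_n)M_n(\mathcal T_R)$ and $\meas(K_n)M_n(\mathcal D)$ tend to
$$
\meas(L^\vee\cap\fg_{\rm ell})/\meas(L^\vee)>0 .
$$
\end{thm}

We first dispose of the tori which are not anisotropic.

\begin{lemma}\label{nonelliptic}
If $\bT$ is not anisotropic and $X\in\ft$ is sufficiently regular, then no discrete series representation contains $\eta_X$.
\end{lemma}

\begin{proof}
Let $M$ be the centralizer of the split part of $T$, and let $MN$ and $M\bar N$ be opposite parabolic subgroups; they are proper. By the choice of $\Lambda$, the group $J^\circ$ is the product of its intersections with $N$, $M$ and $\bar N$, in either order. Since $N\cap M\bar N=\{1\}$, it follows that $N\cap J^\circ TJ^\circ=N\cap J^\circ$.

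Suppose a discrete series representation $\pi$ contains $\eta_X$. It then contains the representation $\sigma$ of $J^\circ$. By \eqref{traceH}, the character of $\sigma$ is nonnegative on $N\cap J^\circ$, so this group fixes a unit vector $v$ in $\sigma$. By Lemma \ref{intertwine}, the coefficient $(\pi(x)v,v)$ is supported in $J^\circ TJ^\circ$. Its integral over $N$ is therefore $\meas(N\cap J^\circ)\ne0$. But discrete series coefficients are cusp forms, by a theorem of Harish-Chandra \cite{W3}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{densitythm}]
Let $C\subset\fg$ be open and compact, and suppose the Fourier transform of $1_C$ is supported in $\fg(\delta_0)$. Define a function $e_C$, supported in $\exp\fg(\delta_0)$, by $e_C(e^Y)=\int_C\psi(-\pr\xi Y)\,d\xi$. Put $m_\pi(C)=\tr\pi(e_C)$. This is additive in $C$ and invariant under conjugation. We have $m_\pi(\varpi^{-n}L^\vee)=\dim\pi^{K_n}$, and $m_\pi(X+\fj_1^\vee)$ is the multiplicity of $\eta_X$ in $\pi$.

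Fix an open compact set $A$. For large $n$, the function $e_{\varpi^{-n}A}$ is a sum of idempotents of characters of an abelian quotient of a small open compact subgroup. So $m_\pi(\varpi^{-n}A)$ is nonnegative and monotone in $A$. The Plancherel formula gives
\begin{equation}\label{plancherel}
\sum_{\pi\in\mathcal D}d(\pi)\,m_\pi(\varpi^{-n}A)\le\meas(\varpi^{-n}A).
\end{equation}
Equality holds if every irreducible $\pi$ with $m_\pi(\varpi^{-n}A)\ne0$ is supercuspidal.

Suppose $A$ consists of regular semisimple elements. We claim that for large $n$, any $\pi$ with $m_\pi(\varpi^{-n}A)\ne0$ contains some $\eta_X$, with $\reg(X)$ large and $\varpi^nX$ near $A$ up to conjugacy.

By monotonicity, we may assume $A=KB$. Here $B$ is a small ball of regular elements in a Cartan subalgebra $\ft$, and $K$ is a small open compact subgroup normalized by $T_c$. For $X\in\varpi^{-n}B$, the lattices $\fj$ and $\fj_1$ do not depend on $X$, and $J^\circ\subset KT_c$. By Lemma \ref{cell}(ii), the sets $y(X+\fj_1^\vee)$, with $y\in K$ and $X\in\varpi^{-n}B$, cover $\varpi^{-n}A$ and lie in it. If two of them meet, their base points agree modulo $\ft(\delta_0)^\vee$, and the two elements $y$ differ by an element of $T_cJ^\circ$; so the sets are equal. The claim follows by additivity.

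Now write $L^\vee=A_0\sqcup A_1\sqcup A_2$, with each set open and compact. Take $A_1$ regular elliptic, $A_2$ regular semisimple and nonelliptic, and $\meas(A_0)<\varepsilon$.

\begin{itemize}
\item By the claim and Lemma \ref{nonelliptic}, $A_2$ contributes nothing to $M_n(\mathcal D)$.
\item By the claim and Theorem \ref{construction}(iv), only $\mathcal T_R$ contributes to $A_1$, and equality holds in \eqref{plancherel}.
\item By \eqref{plancherel}, $A_0$ contributes at most $\meas(\varpi^{-n}A_0)$.
\end{itemize}

Since $\meas(K_n)\meas(\varpi^{-n}L^\vee)=1$, for large $n$ we get
$$
\frac{\meas(A_1)}{\meas(L^\vee)}\le\meas(K_n)M_n(\mathcal T_R)\le\meas(K_n)M_n(\mathcal D)\le\frac{\meas(A_1)+\varepsilon}{\meas(L^\vee)}.
$$
Let $\varepsilon\to0$.
\end{proof}

The proof also shows that each conjugacy class of anisotropic tori, tame or wild, accounts for a positive share of the discrete series.

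\section{Appendix I}

We verify the formal degree conjecture for $\Pi_\varphi$. In this section $G$ and $T$ carry the measures specified in the correction to \cite{HII}. These come from invariant top forms on the split $\mathbb Z$-models and from the self-dual measure on $k$.

\begin{thm}
For sufficiently regular $\theta$, every $\pi\in\Pi_\varphi$ has formal degree $|\gamma(0,\Ad\circ\varphi,\psi)|/|S_\varphi|$.
\end{thm}

\begin{proof}
Let $H_\alpha\in\ft\otimes\bar k$ be the coroot of $\alpha$. The quotient measure on $\fg/\ft$ is given by a Chevalley basis. In that basis the Pfaffian of $\omega_X$ is $\pm\prod_{\alpha>0}\pr X{H_\alpha}$. So Theorem \ref{construction}(i) reads
$$
d(\pi)=\meas(T)^{-1}\prod_{\alpha\in\Phi}|\pr X{H_\alpha}|^{1/2}.
$$
The conjecture is known for tori \cite{HII}. It says $\meas(T)^{-1}=|\gamma(0,\widehat\ft,\psi)|/|\widehat T^\Gamma|$, and we know $\widehat T^\Gamma=S_\varphi$.

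The representation $\Ad\circ\varphi$ is the sum of $\widehat\ft$ and, for each Galois orbit of roots, a representation induced from a unitary character $\theta_\alpha$ of $k_\alpha^\times$. The character $\theta_\alpha$ is $\theta\circ N_{k_\alpha/k}\circ\alpha^\vee$ times a character independent of $\theta$. So for $z$ in a fixed small ideal of $k_\alpha$,
$$
\theta_\alpha(e^z)=\psi\big(\tr_{k_\alpha/k}(z\pr X{H_\alpha})\big).
$$
As $\pr X{H_\alpha}$ is large, $\theta_\alpha$ is ramified, and this formula determines its conductor. Its $L$-factors are $1$, and
$$
|\epsilon(0,\theta_\alpha,\psi\circ\tr_{k_\alpha/k})|=|\pr X{H_\alpha}|_{k_\alpha}^{1/2}=\prod_{\beta\in\Gamma\alpha}|\pr X{H_\beta}|^{1/2}.
$$
Induction changes the $\epsilon$-factor by a constant of absolute value one. Taking the product over the orbits proves the Theorem.
\end{proof}

\end{document}
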